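# Uniform connectivity and the second bounded cohomology of universal lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the second bounded cohomology of the universal lattice $\mathrm{SL}_n(\mathbb Z[x_1,\dots,x_k])$ vanishes for every separable coefficient module, for all $k\ge0$ and $n\ge5$. The same holds for its quotients and their subgroups of finite index. Mimura conjectured this for $n\ge4$; the case $n=4$ remains open. We refine classical connectivity arguments, here those of Suslin, by keeping track of constants. A martingale argument turns one of the resulting bounds into a substitute for the Mautner phenomenon, which needs no ambient locally compact group.

## 1. Introduction

Bounded cohomology associates vector spaces $H^q_b(\Gamma;V)$ to a group $\Gamma$ and a real Banach space $V$ with an isometric $\Gamma$-action. They are computed from bounded cochains, so there is a comparison map
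$$H^q_b(\Gamma;V)\longrightarrow H^q(\Gamma;V).$$
Degree two is the one used in rigidity theory, and the natural coefficients there are the *separable coefficient modules*. These are the separable modules that are dual to a Banach space with an isometric action. They include all separable Hilbert spaces, all separable $L^p$-spaces with $1<p<\infty$, and $\ell^1$ of any countable $\Gamma$-set.

Building on work of Burger–Monod [BM], Monod and Shalom [MS1, Theorem 1.4] showed that $H^2_b$ vanishes with all such coefficients for lattices like $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$. Their proof passes to the ambient Lie group and uses the Mautner phenomenon there. Our first goal is to prove this vanishing for linear groups over arbitrary finitely generated commutative rings, where there is in general no such ambient group. Our second goal is to isolate the tools that replace it.

### 1.1. Vanishing for universal lattices

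The groups $\mathrm{SL}_n(\mathbb Z[x_1,\dots,x_k])$, $n\ge3$, are Shalom's *universal lattices* [Sh]. The elementary group $E_n(R)$ of any finitely generated commutative ring is a quotient of one of them. Mimura [Mi2, Conjecture 1.8 of the arXiv version] conjectured the following statement for $n\ge4$.

**Theorem 1.1.** *Let $n\ge5$ and $k\ge0$. Let $\Gamma$ be a subgroup of finite index in a quotient of $\mathrm{SL}_n(\mathbb Z[x_1,\dots,x_k])$. Then*
$$H^2_b(\Gamma;V)=0$$
*for every separable coefficient $\Gamma$-module $V$.*

For $k=0$ this is the theorem of Monod–Shalom. For $k\ge1$, the strongest earlier results we know of are Mimura's [Mi2, Mi3]. He proved that the comparison map is injective in degree two if $V$ has no invariant vectors and is an $L^p$-space or isomorphic to a Hilbert space. Theorem 1.1 gives vanishing, allows invariant vectors, and places no condition on the geometry of $V$.

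Vanishing, unlike injectivity of the comparison map, is known to pass through measure equivalence. Recall that a group has Monod's property (TT) if all its quasi-cocycles into unitary representations are bounded.

**Corollary 1.2.** *Let $\Lambda$ be a countable group that is measure equivalent to a group as in Theorem 1.1. Then $\Lambda$ has property (TT). Every homomorphism from $\Lambda$ to the mapping class group of a compact orientable surface, or to $\mathrm{Out}(F_r)$, has finite image.*

The last statement was proved in [Mi3] under an $L^2$-integrability assumption on the coupling.

### 1.2. Uniform connectivity and a Mautner principle

Kastenholz and Sroka [KS] derive results on bounded cohomology by rerunning a classical connectivity argument and bounding every filling that it produces. In degree zero, their uniform acyclicity says that a graph has finite diameter. We prove bounds of a similar kind by refining the arguments with which Suslin [Su] showed that $\mathrm{SL}_n$ of a polynomial ring is generated by elementary matrices.

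Let $R$ be a commutative ring. We write $e_1,\dots,e_n$ for the standard columns, $\varepsilon_1,\dots,\varepsilon_n$ for the standard rows, and $e_{ij}(r)=1+re_i\varepsilon_j$. Let $\ell(\gamma)=\ell_R(\gamma)$ be the least number of elementary matrices with product $\gamma$. Let $Q_i\le\mathrm{SL}_n(R)$ be the stabilizer of $e_i$. For $y$ in the finite set $Y=\{e_i\}\cup\{e_i+e_j:i\ne j\}$, consider the abelian group
$$U_y=\{1+yw: w\text{ a row with }wy=0\}.$$

**Theorem 1.3.** *Let $R$ be a commutative ring.*

1. *For $n\ge5$ there is a constant $L=L(n)$ with the following property. Let $H=Q_i\cap Q_j$ with $i\ne j$, let $h\in H$ be an elementary matrix, and let $g\in\mathrm{SL}_n(R)$. Then $g^{-1}hg$ is a product of at most $L$ elements of $g^{-1}Hg\cap\bigcup_{y\in Y}U_y$.*
2. *If $n\ge3$ and $R$ is a Noetherian domain of dimension $d<\infty$, then every element of $E_n(R)$ is a product of at most $4n(d+1)$ elements of $Q_1\cup\dots\cup Q_n$.*
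3. *Under the same assumptions, there is a constant $C=C(n)$ such that $\limsup_j\ell(\gamma^j)/j\le C(d+1)$ for all $\gamma\in E_n(R)$.*

Item (2) says that the coset graph of the $Q_i$ has finite diameter. For polynomial rings over $\mathbb Z$ it is due to Vaserstein [Va], and we include a proof. Item (3) is needed only for trivial coefficients. Item (1) is the key to all other coefficients, through the following result.

Let $U_1,\dots,U_r$ be subgroups of a group $\Gamma$. A pair $(H,h)$ with $h\in H\le\Gamma$ is *uniformly decomposable* if there is an $L$ such that, for all $g\in\Gamma$, the element $g^{-1}hg$ is a product of at most $L$ elements of $g^{-1}Hg\cap(U_1\cup\dots\cup U_r)$.

**Theorem 1.4.** *Let $\Gamma$ be countable, let $U_1,\dots,U_r\le\Gamma$ be amenable, and let $\mathcal P$ be a countable set of uniformly decomposable pairs. There is a mean $m$ on $\Gamma$ with the following property. For every $(H,h)\in\mathcal P$, every separable coefficient $\Gamma$-module $V$, and every bounded $H$-equivariant map $a\colon\Gamma\to V$, the weak-$*$ integral $m(a)\in V$ is fixed by $h$.*

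For a single subgroup $H$ one could average over $H$ itself. The point is that one mean serves many non-amenable subgroups at once. It gives a common normalization of primitives over these subgroups, and the normalized primitives can be glued.

### 1.3. Previous works

Monod [Mo2, Mo3] proved vanishing theorems in higher degrees for lattices, again using the ambient group. Campagnolo–Fournier-Facio–Lodha–Moraschini [CFLM] obtained vanishing with separable coefficients for direct limits such as $\mathrm{GL}_\infty(R)$. In finite rank, [KS] proves stability with trivial coefficients, in a range that depends on the stable rank of $R$. Mimura [Mi1] showed that $\mathrm{SL}_n(R)$ has no unbounded quasimorphisms if $R$ is Euclidean and $n\ge6$.

Several of our techniques have known sources.

- The random walk in Theorem 1.4 is built from rapidly growing Følner sets, as in Kaimanovich–Vershik [KV].
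- Passing between subgroups through their intersections is modelled on [BM, MS1].
- Extracting uniform bounds from a generic matrix is the method of Stepanov [St].
- The use of Mennicke symbols [BMS] to bound word length goes back to Carter, Keller and Paige; see [Mor].

### 1.4. Limitations and outlook

We do not settle the case $n=4$ of Mimura's conjecture. The assumption $n\ge5$ enters twice. Theorem 1.3(1) needs three directions transverse to $e_i$ and $e_j$. The case of trivial coefficients uses Tulenbaev's theorem on unstable $K_2$, which he proved for $n\ge5$.

Item (3) of Theorem 1.3 cannot be strengthened to a bound on $\ell$, since $\ell$ is unbounded on $\mathrm{SL}_3(\mathbb C[x])$ [vdK].

### 1.5. Outline

Section 2 collects the results that we cite. Section 3 deduces Theorem 1.1 and Corollary 1.2 from Theorems 1.3 and 1.4. Section 4 proves Theorem 1.4. Sections 5, 6 and 7 prove the three items of Theorem 1.3.

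## 2. Separable coefficients and Steinberg groups

In this section we state the published results used in the proof of Theorem 1.1.

**Proposition 2.1** ([BM], [Ka], [Mo1]). *Let $G$ be a countable group and $V$ a separable coefficient $G$-module.*

1. *$H^1_b(G;V)=0$.*
2. *There is a nonsingular probability $G$-space $\Omega$, independent of $V$, such that $H^2_b(G;V)$ is isomorphic to the space of bounded measurable equivariant alternating cocycles $\Omega^3\to V$. The isomorphism is natural for weak-$*$ continuous maps of modules.*
3. *If $N$ is normal in $G$, then inflation $H^2_b(G/N;V^N)\to H^2_b(G;V)$ is injective. It is bijective if $N$ is amenable.*
4. *If $G$ has finite index in $G'$, then $H^2_b(G;V)\cong H^2_b(G';\mathrm{Ind}\,V)$.*

Items (1) and (2) follow from the existence of an amenable $G$-space that is doubly ergodic with coefficients. In (2) there are no coboundaries, so a class determines its cocycle almost everywhere.

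We also use two formal facts from [Mo1]. A short exact sequence of Banach modules gives a long exact sequence in bounded cohomology. Moreover, $H^q_b(H;\ell^\infty(G;V))=0$ for all $H\le G$ and $q\ge1$.

The Steinberg group $\mathrm{St}_n(R)$ has generators $x_{kl}(r)$, for $k\ne l$ and $r\in R$, and relations
$$x_{kl}(r)x_{kl}(r')=x_{kl}(r+r'),\qquad [x_{kl}(r),x_{k'l'}(r')]=\begin{cases}1&l\ne k',\ k\ne l',\\ x_{kl'}(rr')&l=k',\ k\ne l'.\end{cases}$$
Our convention is $[a,b]=aba^{-1}b^{-1}$. The kernel of $\mathrm{St}_n(R)\to E_n(R)$ is denoted by $K_2(n,R)$.

**Theorem 2.2.** *Let $P=\mathbb Z[x_1,\dots,x_k]$.*

1. *(Suslin [Su].) If $n\ge3$, then $\mathrm{SL}_n(P)=E_n(P)$.*
2. *(Tulenbaev [Tu].) If $n\ge5$, then $K_2(n,P)\to K_2(P)$ is injective.*
3. *(Quillen [Q]; Milnor [Mil].) $K_2(P)\cong K_2(\mathbb Z)\cong\mathbb Z/2$.*
4. *([Mil, Theorem 5.10 and its proof].) If $n\ge5$, every central extension of $\mathrm{St}_n(P)$ splits.*

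For $n\ge5$, the normal subgroup $K_2(n,P)$ thus has order at most two and is central. It follows that $H^2(\mathrm{SL}_n(P);\mathbb R)=0$.

## 3. Vanishing for universal lattices

In this section we prove Theorem 1.1, assuming Theorems 1.3 and 1.4. The main case is that of a module without invariant vectors.

**Convention 3.1.** Until Section 3.3, we fix $n\ge5$, $P=\mathbb Z[x_1,\dots,x_k]$ and $\Gamma=\mathrm{SL}_n(P)$.

### 3.1. Modules without invariant vectors

**Proposition 3.2.** *If $V$ is a separable coefficient $\Gamma$-module with $V^\Gamma=0$, then $H^2_b(\Gamma;V)=0$.*

We first show that every class vanishes on the stabilizers.

**Lemma 3.3.** *If $V^\Gamma=0$, then every $\alpha\in H^2_b(\Gamma;V)$ restricts to zero on each $Q_i$.*

*Proof.* Write $Q_i=U\rtimes G$, where $U=U_{e_i}$ and $G\cong\mathrm{SL}_{n-1}(P)$. By Proposition 2.1(3), $\alpha|_{Q_i}$ is the inflation of a class $\beta\in H^2_b(G;V^U)$. The image of $\beta$ in $H^2_b(G;V)$ is $\alpha|_G$.

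The same argument for the transposed group $U^T\rtimes G$ shows that $\alpha|_G$ also comes from $H^2_b(G;V^{U^T})$. By Proposition 2.1(2), the cocycle of $\beta$ therefore takes values in $V^U\cap V^{U^T}$. Since $U$ and $U^T$ generate $\Gamma$, this intersection is zero. Hence $\beta=0$. ∎

*Proof of Proposition 3.2.* Let $W=\ell^\infty(\Gamma;V)$, with the action $(\gamma f)(x)=\gamma f(\gamma^{-1}x)$. Its $H$-invariant elements are the bounded $H$-equivariant maps. We view $V\subset W$ as the constant maps, and write $\bar f$ for the image of $f$ in $\overline W=W/V$. The long exact sequence gives isomorphisms
$$H^1_b(H;\overline W)\cong H^2_b(H;V)\qquad(H\le\Gamma),$$
which are compatible with restriction.

Let $\alpha\in H^2_b(\Gamma;V)$ correspond to the bounded cocycle $z\colon\Gamma\to\overline W$. Consider the extension
$$\widetilde\Gamma=\{(f,\gamma)\in W\rtimes\Gamma:\bar f=z(\gamma)\}$$
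of $\Gamma$ by $V$. We will construct a bounded splitting of it.

*Step A: normalized local splittings.* By Theorem 1.3(1), the pairs $(Q_i\cap Q_j,h)$ with $i\ne j$ and $h\in Q_i\cap Q_j$ elementary are uniformly decomposable over the groups $U_y$. Let $m$ be the mean that Theorem 1.4 provides for them.

By Lemma 3.3, there are $a_i\in W$ with $z(h)=\bar a_i-h\bar a_i$ for $h\in Q_i$. After subtracting constants, we may assume $m(a_i)=0$. We obtain homomorphisms
$$s_i\colon Q_i\to\widetilde\Gamma,\qquad s_i(h)=(a_i-ha_i,\,h).$$

*Step B: $s_i$ and $s_j$ agree on the elementary matrices in $H=Q_i\cap Q_j$.* Put $b=a_i-a_j$. Then $\bar b$ is $H$-invariant, so $h\mapsto hb-b$ is a bounded cocycle $H\to V$. By Proposition 2.1(1), we can write $b=a+v$ with $a\in W^H$ and $v\in V$.

Since $m(b)=0$, we have $v=-m(a)$. By Theorem 1.4, every elementary matrix $h\in H$ fixes $v$. Hence $hb=b$, which means $s_i(h)=s_j(h)$.

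*Step C: a global splitting.* The matrix $e_{kl}(r)$ lies in $Q_i$ whenever $i\ne l$. By Step B, the element
$$s(x_{kl}(r)):=s_i(e_{kl}(r))$$
does not depend on the choice of $i\ne l$. Each Steinberg relation involves at most two column indices $l,l'$. It can therefore be checked with a single homomorphism $s_i$, where $i\notin\{l,l'\}$. So we obtain a homomorphism $s\colon\mathrm{St}_n(P)\to\widetilde\Gamma$ over $\Gamma$.

The image of the central subgroup $K_2(n,P)$ lies in $V$ and commutes with a lift of every element of $\Gamma$. It thus lies in $V^\Gamma=0$, and $s$ descends to $\Gamma$. Writing $s(\gamma)=(f(\gamma),\gamma)$, we get a cocycle $f\colon\Gamma\to W$ that lifts $z$.

*Step D: boundedness.* By Theorem 2.2(1) for $n-1$, the group $Q_i$ is generated by the elementary matrices it contains. Hence $s|_{Q_i}=s_i$, and $\|f\|\le2\|a_i\|$ on $Q_i$. By Theorem 1.3(2) and the cocycle identity, $f$ is bounded on $\Gamma$. So $[z]$ comes from $H^1_b(\Gamma;W)=0$, and $\alpha=0$. ∎

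### 3.2. Trivial modules

**Proposition 3.4.** *If $\Gamma$ acts trivially on the separable coefficient module $V$, then $H^2_b(\Gamma;V)=0$.*

*Proof.* By Proposition 2.1(2), we may pair with a countable dense subset of the predual and assume $V=\mathbb R$. Since $H^2(\Gamma;\mathbb R)=0$, every bounded class is represented by the coboundary of a homogeneous quasimorphism $\varphi$. Let $D$ be its defect.

An elementary matrix is conjugate to its inverse, so $\varphi$ vanishes on it. Hence $|\varphi(\gamma)|\le D\,\ell(\gamma)$ for all $\gamma$. By Theorem 1.3(3),
$$|\varphi(\gamma)|=\lim_j|\varphi(\gamma^j)|/j\le DC(k+2).$$
A bounded homogeneous function is zero. ∎

### 3.3. Proofs of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* By Proposition 2.1(3) and (4), we may assume $\Gamma=\mathrm{SL}_n(P)$. The subspace $V^\Gamma$ is weak-$*$ closed, so $V^\Gamma$ and $V/V^\Gamma$ are separable coefficient modules. The latter has no invariant vectors, because $H^1_b(\Gamma;V^\Gamma)=0$. In the exact sequence
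$$H^2_b(\Gamma;V^\Gamma)\to H^2_b(\Gamma;V)\to H^2_b(\Gamma;V/V^\Gamma),$$
the outer terms vanish by Propositions 3.4 and 3.2. ∎

*Proof of Corollary 1.2.* Let $\Lambda$ be measure equivalent to $\Gamma$, and let $\pi$ be a unitary representation of $\Lambda$. As $\Lambda$ is countable, it suffices to treat separable $\pi$. By [MS2, Theorem 4.4], $H^2_b(\Lambda;\pi)$ injects into $H^2_b(\Gamma;\mathrm{Ind}\,\pi)$, which is zero. So every quasi-cocycle of $\Lambda$ is within bounded distance of a cocycle.

The group $\Gamma$ has property (T) [EJ], and hence so does $\Lambda$ [Fu]. Therefore these cocycles are bounded, which proves (TT). By [Mi3], a countable group with (TT) has only finite images in mapping class groups and in $\mathrm{Out}(F_r)$. ∎

## 4. A uniform Mautner principle

In this section we prove Theorem 1.4. The mean is the limiting distribution of a random walk whose steps are Følner measures at ever larger scales. Martingale convergence shows that these steps barely move the averaged function. Uniform decomposability converts this into invariance.

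*Proof of Theorem 1.4.* Enumerate $\mathcal P$. For each pair $(H,h)$ and each $g\in\Gamma$, fix a decomposition of $g^{-1}hg$ as in the definition.

*Step A: the mean.* We define finitely supported probability measures $\mu_1,\mu_2,\dots$ inductively. Let $S_{N-1}$ be the support of $\mu_1*\dots*\mu_{N-1}$, with $S_0=\{1\}$. Let $\Phi_N$ be the finite set of factors that occur in the decompositions for the first $N$ pairs and all $g\in S_{N-1}$. By amenability, there are finitely supported probability measures $\rho_{N,j}$ on $U_j$ with
$$\|u\rho_{N,j}-\rho_{N,j}\|_1\le 1/N\qquad(u\in\Phi_N\cap U_j).$$
Put $\mu_N=\frac1r\sum_j\rho_{N,j}$.

Fix a free ultrafilter on $\mathbb N$. Let $m_N$ be the limit along it, in the space of means, of $\mu_{N+1}*\dots*\mu_M$ as $M\to\infty$. Then $m_{N-1}=\mu_N*m_N$. We set $m=m_0$.

*Step B: a martingale.* Let $(H,h)\in\mathcal P$ have constant $L$, and let $a\colon\Gamma\to V$ be bounded and $H$-equivariant. The weak-$*$ integrals
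$$F_N(g)=\int a(gx)\,dm_N(x)$$
are $H$-equivariant in $g$ and bounded by $\|a\|$. They satisfy $F_{N-1}(g)=\sum_s\mu_N(s)F_N(gs)$.

Let $g_N=s_1\cdots s_N$, where the $s_i$ are independent with laws $\mu_i$. Then $X_N=F_N(g_N)$ is a bounded $V$-valued martingale with expectation $m(a)$. A separable dual space has the Radon–Nikodým property, so bounded martingales in it converge in $L^1$-norm [DU, Chapters III and V]. In particular,
$$\mathbb E\|X_N-X_{N-1}\|\to0.\tag{4.1}$$

*Step C: invariance.* Let $N$ be so large that $(H,h)$ is among the first $N$ pairs, and let $g\in S_{N-1}$. Put
$$v=F_{N-1}(g),\qquad v_j=\sum_s\rho_{N,j}(s)F_N(gs),\qquad D(g)=\sum_s\mu_N(s)\|F_N(gs)-v\|.$$
Since $\rho_{N,j}\le r\mu_N$, we have $\|v_j-v\|\le rD(g)$.

Let $u\in U_j$ be a factor in the decomposition of $g^{-1}hg$, and put $h'=gug^{-1}$. Then $h'\in H$, so equivariance gives
$$h'v_j=\sum_s\rho_{N,j}(s)F_N(gus).$$
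Thus $\|h'v_j-v_j\|\le\|a\|/N$, and so $\|h'v-v\|\le2rD(g)+\|a\|/N$. The element $h$ is a product of at most $L$ such elements $h'$, and the action is isometric. Hence
$$\|hv-v\|\le L\bigl(2rD(g)+\|a\|/N\bigr).$$
Averaging over $g=g_{N-1}$ gives
$$\|h\,m(a)-m(a)\|\le L\bigl(2r\,\mathbb E\|X_N-X_{N-1}\|+\|a\|/N\bigr).$$
The right-hand side tends to zero by (4.1). ∎

## 5. Uniform generation of stabilizers

In this section we prove Theorem 1.3(1). We first prove a generation statement over every commutative ring, and then obtain the constant from the generic case.

For a column $x$ and a row $w$ with $wx=0$, put $T(x,w)=1+xw$. Direct multiplication gives the following identities, whenever the left-hand sides are defined:
$$T(x,w)T(x',w)=T(x+x',w),\qquad T(x,w)T(x,w')=T(x,w+w'),$$
$$[T(x,w),T(x',w')]=T\bigl(x,(wx')w'\bigr)\quad\text{if }w'x=0.\tag{5.1}$$

**Lemma 5.1.** *Let $n\ge5$, and let $t_1,t_2$ be part of a basis of $R^n$. Let $\mathcal R$ be the module of rows that annihilate $t_1$ and $t_2$. Let $K$ be the group generated by the $T(y,w')$ with $y\in Y$, $w'\in\mathcal R$ and $w'y=0$. If $w\in\mathcal R$ is unimodular and $wx=0$, then $T(x,w)\in K$.*

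*Proof.* The set
$$A=\{x\in\ker w: T(x,cw)\in K\text{ for all }c\in R\}$$
is a submodule of $\ker w$. It suffices to show that $A_{\mathfrak m}=(\ker w)_{\mathfrak m}$ for each maximal ideal $\mathfrak m$. We use a bar for the image of a column in the vector space $(R/\mathfrak m)^n/\langle t_1,t_2\rangle$, which has dimension $n-2\ge3$.

Choose a standard basis vector $y_0$ with $wy_0\notin\mathfrak m$. Then $\bar y_0\ne0$. Let $Y_0$ be the set of $y\in Y$ for which $\bar y_0,\bar y$ are independent. Some $e_l$ lies in $Y_0$, and if $e_j\notin Y_0$, then $e_j+e_l\in Y_0$. So $Y_0$ generates $R^n$. Consequently the columns
$$x_y=(wy_0)\,y-(wy)\,y_0\qquad(y\in Y_0)$$
generate $(\ker w)_{\mathfrak m}$.

Fix $y\in Y_0$ and put $x=x_y$. Choose a standard basis vector $y'$ such that $\bar y_0,\bar y,\bar y'$ are independent. The matrix with columns $t_1,t_2,y_0,y,y'$ has a maximal minor $s\notin\mathfrak m$. Cramer's rule gives $\psi\in\mathcal R$ with $\psi y_0=\psi y=0$ and $\psi y'=s$. For all $c\in R$,
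$$T(x,c\psi)=T\bigl(y,c(wy_0)\psi\bigr)\,T\bigl(y_0,-c(wy)\psi\bigr)\in K.$$
The row $w'=sw-(wy')\psi$ lies in $\mathcal R$ and annihilates both $x$ and $y'$. By (5.1),
$$T(x,csw')=[T(x,\psi),T(y',cw')]\in K.$$
Since $s^2w=sw'+s(wy')\psi$, we conclude that $T(x,cs^2w)\in K$ for all $c$. So $s^2x_y\in A$, as required. ∎

*Proof of Theorem 1.3(1).* Write $h=e_{kl}(r)$ with $l\notin\{i,j\}$. Then
$$g^{-1}hg=T(rg^{-1}e_k,\ \varepsilon_lg).$$
The row $\varepsilon_lg$ is unimodular and annihilates $t_1=g^{-1}e_i$ and $t_2=g^{-1}e_j$. The generators of $K$ in Lemma 5.1 fix $t_1$ and $t_2$, so they lie in $g^{-1}Hg\cap\bigcup_yU_y$. They are closed under inversion.

Apply Lemma 5.1 to the ring $\mathbb Z[\mathrm{SL}_n][r]$, with $g$ the generic matrix and $r$ an indeterminate. This gives a decomposition of some finite length, which specializes to every $R$, $g$ and $r$. Let $L$ be the maximum of these lengths over the finitely many choices of $i,j,k,l$. ∎

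## 6. Uniform connectivity over Noetherian rings

In this section we prove Theorem 1.3(2) by a uniform version of Suslin's argument for unimodular columns with a monic entry. The first two lemmas are used again in Section 7.

**Convention 6.1.** From now on $n\ge3$, and $R$ is a Noetherian domain of dimension $d$. For a finite nonempty set $S$ of primes, $R_S$ is the semi-local ring obtained by inverting all elements outside $\bigcup S$. A matrix in $\mathrm{SL}_n(B[t])$ is *monic* if all its leading principal minors $\Delta_1,\dots,\Delta_n$ are monic polynomials.

### 6.1. Partitions of unity and monic paths

**Lemma 6.2.** *Suppose that $\Sigma\subset R$ contains an element outside $\bigcup S$ for every $S$. Then there are $0=b_0,b_1,\dots,b_{d+1}=1$ in $R$ such that each $b_{i+1}-b_i$ is a multiple of an element of $\Sigma$.*

*Proof.* Choose $\sigma_0,\dots,\sigma_d\in\Sigma$ successively, with $\sigma_i$ outside the minimal primes of $(\sigma_0,\dots,\sigma_{i-1})$. By induction, every prime containing $\sigma_0,\dots,\sigma_i$ has height greater than $i$. Hence $1=\sum c_i\sigma_i$ for some $c_i\in R$. Let the $b_i$ be the partial sums. ∎

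**Lemma 6.3.** *For every $\gamma\in E_n(R)$ there is a monic $g\in\mathrm{SL}_n(R[t])$ with $g(0)=1$ and $g(1)=\gamma$.*

*Proof.* Put $\tau=t^3-t$ and $\delta=1+\tau^2$. Let $\lambda\in\mathrm{SL}_n(\mathbb Z[t])$ be the $(n-1)$-st symmetric power of
$$\begin{pmatrix}\delta&\tau\\ \tau&1\end{pmatrix}=\begin{pmatrix}1&0\\ \tau/\delta&1\end{pmatrix}\begin{pmatrix}\delta&0\\0&\delta^{-1}\end{pmatrix}\begin{pmatrix}1&\tau/\delta\\0&1\end{pmatrix}.$$
Then $\lambda(0)=\lambda(1)=1$. We compute in $R((t^{-1}))$, where $\tau/\delta$ has degree $-3$. The factorization shows that
$$\Lambda^i\lambda=\delta^{i(n-i)}(\Pi+Z).$$
Here $\Pi$ is the coordinate projection onto $e_1\wedge\dots\wedge e_i$, and all entries of $Z$ have degree at most $-3$.

Write $\gamma=\prod_{\nu=1}^Ke_{k_\nu l_\nu}(r_\nu)$, and put
$$g=\prod_{\nu=1}^K\lambda\,e_{k_\nu l_\nu}(r_\nu t).$$
Then $g(0)=1$ and $g(1)=\gamma$. The matrices $X_\nu=\Lambda^ie_{k_\nu l_\nu}(r_\nu t)$ have entries of degree at most one, and $\Pi X_\nu\Pi=\Pi$.

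Expand the product $\Pi(\Pi+Z)X_1\cdots(\Pi+Z)X_K\Pi$, and cut each term into blocks between consecutive factors $\Pi$. A block without $Z$ equals $\Pi$. A block with $p\ge1$ factors $Z$ has at most $p+1$ factors $X_\nu$, so its degree is at most $-3p+p+1<0$. Hence $\Delta_i(g)=\delta^{Ki(n-i)}(1+O(t^{-1}))$ is monic. ∎

### 6.2. Proof of Theorem 1.3(2)

Let $\gamma\in E_n(R)$, and let $v=(f,v_2,\dots,v_n)^T$ be the first column of the matrix $g$ from Lemma 6.3. Then $f$ is monic, $v(0)=e_1$ and $v(1)=\gamma e_1$. Let $\Sigma$ be the set of nonzero $\sigma\in R$ of the form
$$\sigma=pf+qf',\qquad f'=v_2+\sum_{j\ge3}c_jv_j,\qquad p,q,c_j\in R[t].$$

We check the assumption of Lemma 6.2. The ring $R_S[t]/(f)$ is finite over $R_S$, so it has finitely many maximal ideals. None of them contains all of $v_2,\dots,v_n$. By prime avoidance, we can choose $c_j\in R[t]$ so that none of them contains $f'$. Then $f$ and $f'$ generate the unit ideal of $R_S[t]$. Clearing denominators gives an element of $\Sigma$ outside $\bigcup S$.

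Now let $\sigma\in\Sigma$, and let $b,b'\in R$ be congruent modulo $\sigma$. The matrix $N=\begin{pmatrix}f&-q\\ f'&p\end{pmatrix}$ has determinant $\sigma$, and $N(b')\equiv N(b)$ modulo $\sigma$. Hence
$$M=\sigma^{-1}N(b')\,\mathrm{adj}\,N(b)$$
lies in $\mathrm{SL}_2(R)\subset Q_n$. It maps $(f(b),f'(b))^T$ to $(f(b'),f'(b'))^T$. We pass from $v(b)$ to $v(b')$ in four steps.

1. Replace $v_2(b)$ by $f'(b)$, using $n-2$ elementary matrices.
2. Replace $v_j(b)$ by $v_j(b')$ for all $j\ge3$, using $2(n-2)$ elementary matrices. This is possible because the differences lie in $\sigma R\subset f(b)R+f'(b)R$.
3. Apply $M$.
4. Replace $f'(b')$ by $v_2(b')$, using $n-2$ elementary matrices.

This uses $4n-7$ elements of $\bigcup Q_i$. By Lemma 6.2, we have $\gamma e_1=\gamma'e_1$ for a product $\gamma'$ of at most $(4n-7)(d+1)$ such elements. Finally, $\gamma'^{-1}\gamma\in Q_1$. ∎

## 7. Uniform bounds for powers

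In this last section we prove Theorem 1.3(3). We refine Suslin's local-global principle so that it preserves linear bounds on length. Locally, a monic matrix is then close to a single Mennicke symbol, and the powers of such a symbol can be reduced modulo a fixed monic polynomial.

For a commutative ring $A$, let $\|g\|$ be the least number of $\mathrm{GL}_n(A)$-conjugates of elementary matrices with product $g$. The possibly infinite distance $\|gh^{-1}\|$ is invariant under left and right multiplication. We write $g\approx h$ if this distance is bounded by a constant that depends only on $n$. In particular, $g$ is close in this sense to its conjugate by any signed permutation matrix of determinant one.

### 7.1. Uniform patching

**Lemma 7.1.** *There is $\kappa=\kappa(n)$ such that, for every commutative ring $A$ and every $\gamma\in\mathrm{GL}_n(A)$, the matrix $\gamma e_{ij}(y_1y_2)\gamma^{-1}$ is a product of at most $\kappa$ elementary matrices over $A[y_1,y_2]$ whose off-diagonal entries lie in the ideal $(y_1,y_2)$. In particular, $\ell(g)\le\kappa\|g\|$.*

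*Proof.* This is Suslin's decomposition. Put $v=\gamma e_i$, $w=\varepsilon_j\gamma^{-1}$ and $u=\varepsilon_i\gamma^{-1}$. Since $uv=1$ and $wv=0$,
$$w=\sum_{k<l}(w_ku_l-w_lu_k)(v_l\varepsilon_k-v_k\varepsilon_l).$$
Each summand $w'$ annihilates $v$ and some $e_m$. The matrix in question is the product of the $T(v,y_1y_2w')$. Write $v=v'+v_me_m$. By (5.1),
$$T(v,y_1y_2w')=[T(y_1v',\varepsilon_m),T(e_m,y_2w')]\cdot T(e_m,y_1y_2v_mw').$$
Each of the five factors on the right is a product of at most $n-1$ elementary matrices of the required kind. ∎

**Lemma 7.2.** *Let $h\in\mathrm{SL}_n(R[t])$, and suppose that $\ell_{R_S[t]}(h)\le L$ for every $S$. Then $\ell_R(h(1)h(0)^{-1})\le\kappa(d+1)L$.*

*Proof.* Fix $S$, and write $h=u_1(t)\cdots u_L(t)$ with $u_\nu$ elementary over $R_S[t]$. Put $\gamma_\nu=u_1(t)\cdots u_{\nu-1}(t)$. Then
$$h(t+y)h(t)^{-1}=\prod_\nu\gamma_\nu\,u_\nu(t+y)u_\nu(t)^{-1}\,\gamma_\nu^{-1}.$$
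The matrix $u_\nu(t+y)u_\nu(t)^{-1}$ is elementary, with off-diagonal entry divisible by $y$. Substitute $y=y_1y_2$. By Lemma 7.1, we obtain a product of at most $\kappa L$ elementary matrices over $R_S[t,y_1,y_2]$ with off-diagonal entries in $(y_1,y_2)$.

Let $s\in R\setminus\bigcup S$ be a common denominator of their coefficients. For $b,c\in R$, the substitution $t=b$, $y_1=s$, $y_2=sc$ puts all entries into $R$. So $\ell_R(h(b')h(b)^{-1})\le\kappa L$ whenever $b'-b\in s^2R$. Apply Lemma 6.2 to the set of these elements $s^2$. ∎

### 7.2. Monic Mennicke symbols

Let $B$ be a semi-local commutative ring, and put $A=B[t]$. We use the standard fact that, in a semi-local ring, a coset $a+I$ contains a unit whenever $a$ and the ideal $I$ generate the unit ideal. It applies to $B$, and to $A/(f)$ for monic $f$.

For comaximal $a,b\in A$, let $M(a,b)\in\mathrm{SL}_2(A)\subset\mathrm{SL}_n(A)$ be a matrix with first row $(a,b)$. Two choices differ by one elementary matrix.

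**Lemma 7.3.** *We have*
$$M(a,b)\approx M(a+cb,b),\qquad M(a,b)\approx M(b,a),\qquad M(a,b)M(a',b)\approx M(aa',b).$$

*Proof.* The first relation is a column operation. For the second, multiply on the right by $\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and conjugate by $\mathrm{diag}(1,-1,-1,1,\dots,1)$.

For the third, conjugate $M(a',b)$ by a signed permutation and compute
$$\begin{pmatrix}a&b&0\\p&q&0\\0&0&1\end{pmatrix}\begin{pmatrix}a'&0&b\\0&1&0\\p'&0&q'\end{pmatrix}=\begin{pmatrix}aa'&b&ab\\pa'&q&pb\\p'&0&q'\end{pmatrix}.$$
Subtract $a$ times the second column from the third, and then add $q'$ times the second row to the third. The last column becomes $(0,-1,0)^T$. Use it to clear the second row. A signed swap of the last two rows now gives $M(aa',b)$. ∎

**Lemma 7.4.** *If $f$ is monic of degree $e$, then $\|M(f,a)\|\le C_1(e+1)$, where $C_1$ depends only on $n$.*

*Proof.* We use induction on $e$; the case $e=0$ is clear. Let $e\ge1$. After one column operation and one row operation, the matrix is $\begin{pmatrix}f&a\\p&q\end{pmatrix}$ with $\deg a,\deg p<e$. Then $fq=1+ap$ gives $\deg q<e$.

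Since $a(0)$ and $q(0)$ are comaximal, there is $c\in B$ such that $a(0)+cq(0)$ is a unit. Adding $c$ times the second row to the first keeps $f$ monic of degree $e$ and keeps $\deg a<e$. So we may assume that $a(0)$ is a unit.

Then $f-f(0)a(0)^{-1}a=tf'$, where $f'$ is monic of degree $e-1$. Lemma 7.3 gives
$$M(f,a)\approx M(t,a)M(f',a),\qquad M(t,a)\approx M(t,a(0))\approx M(1,a(0))\approx1.$$
Thus lowering the degree by one costs a constant that depends only on $n$. ∎

**Lemma 7.5.** *Let $g\in\mathrm{SL}_n(A)$ be monic, with entries of degree at most $N$. Then $g\approx M(f,a)$ for some monic $f$ whose degree is bounded in terms of $n$ and $N$ only.*

*Proof.* *Step A: reducing the size.* Let $g\in\mathrm{SL}_r(A)$ be monic, where $3\le r\le n$. Let $v_1,\dots,v_r$ be its columns and $(f,a_2,\dots,a_r)$ its first row. Choose $c_2,\dots,c_{r-1}\in A$, reduced modulo $f$, such that
$$a=a_r+\sum_jc_ja_j$$
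is a unit modulo $f$. Replace each $c_j$ by $c_j+t^{(r-j)(rN+1)}f$. Now the $c_j$ are monic. Their degrees exceed $rN$, and they decrease in steps larger than $rN$.

Let $g'$ be the matrix with columns
$$v_1,\quad v_r+\textstyle\sum_jc_jv_j,\quad -v_2,\ \dots,\ -v_{r-1}.$$
It has determinant one, and $g'\approx g$. For $2\le i<r$, we have
$$\Delta_i(g')=c_i\Delta_i(g)+\sum_{j>i}c_j\,\theta_j+\theta,$$
where $\theta$ and the $\theta_j$ are minors of $g$. These have degree at most $rN$, so $g'$ is monic.

The first row of $g'$ begins with $(f,a)$. Choose $M(f,a)$ with its lower left entry reduced modulo $f$, so that all its entries have bounded degree. The first row of $g'M(f,a)^{-1}$ begins with $(1,0)$, and its minors $\Delta_i$ with $i\ge2$ are those of $g'$. Clearing the first row and column does not change these minors. It gives $\mathrm{diag}(1,g'')$ with $g''\in\mathrm{SL}_{r-1}(A)$ monic. Hence
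$$g\approx\mathrm{diag}(g'',1)\,M(f,a).$$
By induction, $g$ is close to a product of $n-1$ symbols with monic first entries. All degrees are bounded in terms of $n$ and $N$.

*Step B: merging two symbols.* Consider $M(f,a)M(h,b)$, where $f$ and $h$ are monic and all four entries have degree at most $N'$. Replacing $a$ by $a+t^{N'+1}f$, we may assume that $a$ is monic.

Choose $c$, reduced modulo $h$, such that $f+ca$ is a unit modulo $h$. Replace $c$ by $c+t^{N'+1}h$. Then $f'=f+ca$ is monic and comaximal with $h$. By the Chinese remainder theorem, there is $x$ with $x\equiv a$ modulo $f'$ and $x\equiv b$ modulo $h$. We may take $x$ reduced modulo $f'h$. Lemma 7.3 gives
$$M(f,a)M(h,b)\approx M(f',x)M(h,x)\approx M(f'h,x).$$
The degrees of $f'h$ and $x$ are bounded in terms of $N'$. Applying this step $n-2$ times proves the lemma. ∎

### 7.3. Proof of Theorem 1.3(3)

Let $\gamma\in E_n(R)$, and let $g$ be the monic path from Lemma 6.3. Fix $S$ and work over $R_S[t]$. By Lemma 7.5, we have $g\approx M(f,a)$ with $f$ monic of degree at most $e$. Here $e$ depends on $g$ but not on $S$.

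Since the distance is bi-invariant, $g^j$ is within $C_2j$ of $M(f,a)^j$. By Lemma 7.3, $M(f,a)^j$ is within $C_3j$ of $M(f,a^j)$. The constants $C_2$ and $C_3$ depend only on $n$. Lemma 7.4 bounds $\|M(f,a^j)\|$ independently of $j$, so
$$\|g^j\|\le(C_2+C_3)\,j+C_1(e+1).$$
We have $g^j(0)=1$ and $g^j(1)=\gamma^j$. Lemmas 7.1 and 7.2 therefore give
$$\ell_R(\gamma^j)\le\kappa^2(d+1)\bigl((C_2+C_3)\,j+C_1(e+1)\bigr).$$
The claim follows with $C=\kappa^2(C_2+C_3)$. ∎
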